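# Realising rank functions on triangulated categories over regular rings and skew fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real-valued rank function on a triangulated category over a field is induced by a triangle functor to the finitely generated projective modules over a von Neumann regular ring. For integral rank functions the ring can be taken to be a skew field. The functor is unique up to common extension, and both statements lift to dg enhancements. Without a ground field we determine the exact obstruction. The method also shows that every Sylvester rank function on an algebra over a field comes from a regular ring.

## 1. Introduction

Throughout, $k$ is a field or $\mathbb Z$. Categories are essentially small and $k$-linear, and functors are $k$-linear.

A *rank function* on a triangulated category $\mathcal C$ assigns a real number $\rho(f)\ge0$ to each morphism. It is required to be $\Sigma$-invariant and additive on direct sums, and to satisfy $\rho(f)+\rho(g)=\rho(1_Y)$ for every triangle $X\xrightarrow{f}Y\xrightarrow{g}Z\to\Sigma X$. It is *integral* if its values are integers.

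### Previous results

Chuang and Lazarev introduced rank functions. They showed that *localising prime* rank functions classify Verdier quotients that are simple, that is, equivalent to vector spaces over a graded skew field [CL, Theorems 6.4, 6.5]. In their introduction they ask to what extent general triangle functors to simple categories are captured by rank functions.

Conde, Gorsky, Marks and Zvonareva identified rank functions on $\mathcal C$ with $\Sigma$-invariant additive functions on the abelian category $\operatorname{mod}\mathcal C$ [CGMZ, Theorem A]. They deduced two classifications:

* *Exact basic* rank functions classify CE-quotient functors to locally finite triangulated categories (Theorem C).
* *Idempotent basic* rank functions on $\operatorname{per}A$ classify homological epimorphisms of dg algebras $A\to B$ with $\operatorname{per}B$ locally finite (Theorem F).

These exclude all non-integral rank functions, such as general masses of stability conditions. They also exclude some prime ones [CGMZ, §6]. Later work treats $(d+2)$-angulated categories [Nk] and kernels of integral rank functions [BWZ].

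For rings, integer-valued Sylvester rank functions come from skew fields [Co, Ma]. On an algebra over a field, those with values in $\frac1n\mathbb Z$ come from simple artinian rings [Sc, Chapter 7]. Whether all real-valued ones on such an algebra come from von Neumann regular rings has, to our knowledge, remained open. See [JZ, §5] for background and [JL] for special cases.

### New results

A *measured category* is an abelian category with a real-valued function $\ell$ on objects that is additive on short exact sequences and positive on non-zero objects. We put $\operatorname{rk}f=\ell(\operatorname{im}f)$. The category is *split* if all its short exact sequences split.

A *split target* is a split measured category with a length-preserving autoequivalence $\Sigma$. It is triangulated in the standard way: $X\to Y\to Z\to\Sigma X$ is a triangle exactly when the associated long sequence is exact.

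A *rank ring* is a von Neumann regular $k$-algebra $U$ with a function $\dim$ that makes the category $\operatorname{proj}U$ of finitely generated projective right modules measured, with $\dim U=1$. We regard $\operatorname{proj}U$ as a split target with $\Sigma=\mathrm{id}$. If $U$ is a skew field, this is a simple triangulated category.

A triangle functor $F$ from $\mathcal C$ to a split target induces the rank function $\rho_F(f)=\operatorname{rk}Ff$. Call $F_1:\mathcal C\to\mathcal S_1$ and $F_2:\mathcal C\to\mathcal S_2$ *equivalent* if there are rank-preserving triangle functors $G_i:\mathcal S_i\to\mathcal S$ to a third split target with $G_1F_1\cong G_2F_2$ as triangle functors.

**Theorem 1.** *For any triangulated category $\mathcal C$, the map $F\mapsto\rho_F$ is a bijection between equivalence classes of triangle functors from $\mathcal C$ to split targets and rank functions satisfying*
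$$\rho(p\cdot1_X)=\rho(p^2\cdot 1_X)\quad\text{for all objects }X\text{ and all primes }p.\tag{$*$}$$
*If $k$ is a field, then $(*)$ always holds, and every rank function is induced by a triangle functor $\mathcal C\to\operatorname{proj}U$ for some rank ring $U$. If the rank function is also integral, $U$ can be taken to be a skew field.*

Over a field, the abelian category in [CGMZ, Theorem A] can thus be replaced by a split one. The resulting classification by triangle functors needs none of the hypotheses "exact", "basic" or "integral". Our functors are not required to be quotient functors, and [CGMZ, Theorem C] shows that they cannot be in general.

Theorem 1 and the next corollary answer the question of Chuang and Lazarev.

**Corollary 2.** *A rank function $\rho$ on an arbitrary triangulated category is the pull-back of dimension along a triangle functor to a simple triangulated category if and only if it is integral and one of the following holds:*

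* *there is a prime $p$ with $\rho(p\cdot1_X)=0$ for all $X$;*
* *$\rho(p\cdot 1_X)=\rho(1_X)$ for all primes $p$ and all $X$.*

Condition $(*)$ can fail even for prime rank functions. On the bounded derived category of finite abelian $2$-groups, put $\rho(f)=\sum_i\operatorname{length}\operatorname{im}H^if$. Then $\rho(2\cdot1_{\mathbb Z/4})=1$ and $\rho(4\cdot1_{\mathbb Z/4})=0$.

For the dg statements, $U[t^{\pm1}]$ has zero differential, and $t$ has degree $1$ and commutes with $U$.

**Theorem 3.** *Let $k$ be a field and $\mathscr C$ a pretriangulated dg category.*

(a) *Every rank function on $H^0\mathscr C$ is induced by a quasi-functor $\mathscr C\to\operatorname{per}_{dg}U[t^{\pm1}]$ with $U$ a rank ring. In the integral case $U$ can be taken to be a skew field.*

(b) *Let $\Phi_i:\mathscr C\to\mathscr D_i$ ($i=1,2$) be quasi-functors to pretriangulated dg categories such that the $H^0\mathscr D_i$ are split targets. They induce the same rank function if and only if $\Psi_1\Phi_1\cong\Psi_2\Phi_2$ for some rank ring $U$ and rank-preserving quasi-functors $\Psi_i:\mathscr D_i\to\operatorname{per}_{dg}U[t^{\pm1}]$.*

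**Corollary 4.** *Let $A$ be a cofibrant dg algebra over a field and $\rho\neq0$ a rank function on $\operatorname{per}A$. There are a regular algebra $V$, a function $\dim$ making $\operatorname{proj}V$ measured, and a dg algebra homomorphism $A\to V[t^{\pm1}]$ such that*
$$\rho(1_X)=\dim H^0\big(X\otimes^L_AV[t^{\pm1}]\big).$$
*If $\rho$ is integral, one can take $V=M_n(D)$, where $D$ is a skew field, $n=\rho(1_A)$, and $\dim$ is composition length.*

**Theorem 5.** (a) *A Sylvester matrix rank function on a ring is pulled back from a von Neumann regular ring if and only if $\operatorname{rk}(p)=\operatorname{rk}(p^2)$ for every prime $p$. In particular, this holds for all Sylvester matrix rank functions on algebras over fields.*

(b) *Let $R_1\leftarrow R_0\to R_2$ be any ring homomorphisms. Sylvester matrix rank functions on $R_1$ and $R_2$ that agree on $R_0$ have a common extension to $R_1*_{R_0}R_2$.*

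The main new tool is the gluing lemma of §3. Its formula is modelled on the shrunk-subspace formula for non-commutative rank [Co, FR]. The idea of building ring extensions by inverting maps over triangular matrix rings comes from [Sc].

## 2. Sylvester ranks and abelian envelopes

A *Sylvester rank* on an additive category is a function $\operatorname{rk}$ from morphisms to $\mathbb R_{\ge0}$ such that

* **(S1)** $\operatorname{rk}(gf)\le\min(\operatorname{rk}f,\operatorname{rk}g)$;
* **(S2)** $\operatorname{rk}(f\oplus g)=\operatorname{rk}f+\operatorname{rk}g$;
* **(S3)** $\operatorname{rk}\begin{pmatrix}f&h\\0&g\end{pmatrix}\ge\operatorname{rk}f+\operatorname{rk}g$.

Write $\operatorname{rk}X=\operatorname{rk}1_X$. Condition $(*)$ makes sense for any Sylvester rank.

The rank of a measured category is a Sylvester rank. So is any rank function on a triangulated category, by [CL, §2] or [CGMZ, Theorem A]. A Sylvester matrix rank function on a ring $R$ is a Sylvester rank on finitely generated free modules with $\operatorname{rk}R=1$.

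In a measured category, $f:X\to Y$ is monic exactly when $\operatorname{rk}f=\ell(X)$, and epic exactly when $\operatorname{rk}f=\ell(Y)$. A complex $X\xrightarrow fY\xrightarrow gZ$ is exact at $Y$ exactly when $\operatorname{rk}f+\operatorname{rk}g=\ell(Y)$. Hence a rank-preserving functor to a measured category is exact if its source is measured. It is homological if its source is a triangulated category with a rank function.

The next lemma is essentially due to Malcolmson [Ma] and Crawley-Boevey [CB]; see also [LZ, §4]. We prove the form we need.

**Lemma 2.1.** *Let $\mathcal E$ be an additive category with a Sylvester rank. There is a rank-preserving functor $H:\mathcal E\to\mathcal A$ to a measured category, called the envelope, with these properties:*

1. *Every object of $\mathcal A$ is a subquotient of some $HX$.*
2. *A rank-preserving autoequivalence $\Sigma$ of $\mathcal E$ induces one of $\mathcal A$, with $H\Sigma\cong\Sigma H$.*
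3. *If the rank on $\mathcal E$ is integral, or satisfies $(*)$, then so does the rank on $\mathcal A$.*

*Proof.* For $f:X\to Y$ put $d(f)=\operatorname{rk}Y-\operatorname{rk}f$. Suppose $g:X'\to Y'$, $u:Y\to Y'$ and $v:X\to X'$ satisfy $uf=gv$. Then
$$\begin{pmatrix}f&0&1\\0&g&u\end{pmatrix}=\begin{pmatrix}1&0\\u&1\end{pmatrix}\begin{pmatrix}1&0\\0&g\end{pmatrix}\begin{pmatrix}f&0&1\\-v&1&0\end{pmatrix}.$$
By (S1)–(S3), $\operatorname{rk}f+\operatorname{rk}(g\ \ u)\le\operatorname{rk}Y+\operatorname{rk}g$. Equivalently,
$$d(g)\le d(f)+d\big((g\ \ u)\big).\tag{1}$$

Embed $\mathcal E$ in the category $\operatorname{mod}\mathcal E$ of finitely presented contravariant functors. Every map $\operatorname{coker}f\to\operatorname{coker}g$ lifts to such a pair $u,v$, and its cokernel is $\operatorname{coker}(g\ \ u)$. If the map is an isomorphism, then $(g\ \ u)$ is a split epimorphism, and (1) gives $d(g)\le d(f)$. By symmetry, $d$ depends only on the cokernel.

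So $d$ is a function on $\operatorname{mod}\mathcal E$, additive on direct sums. By (1), $d(M)-d(N)+d(L)\ge0$ whenever $M\to N\to L\to0$ is exact.

Let $\mathcal F$ be the category of finitely presented covariant functors on $\operatorname{mod}\mathcal E$. Since $\operatorname{mod}\mathcal E$ has cokernels, $\mathcal F$ is abelian, its projectives are the representable functors, and each object has a resolution
$$0\to(L,-)\to(N,-)\to(M,-)\to T\to0$$
with $M\to N\to L\to0$ exact. By the resolution theorem for $K_0$, the formula $\ell(T)=d(M)-d(N)+d(L)$ defines an additive function on $\mathcal F$. It is non-negative.

Let $\mathcal A$ be the Serre quotient $\mathcal F^{op}/\ker\ell$, and let $HX=(X,-)$. The kernel of $(f,-):(Y,-)\to(X,-)$ is $(\operatorname{coker}f,-)$. Hence $\operatorname{rk}Hf=\operatorname{rk}Y-d(f)=\operatorname{rk}f$.

Each $(M,-)$ embeds in some $(Y,-)$ with $Y\in\mathcal E$, which gives property 1. Property 2 and integrality are clear from the construction.

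In a measured category, $(*)$ for an object $X$ and a prime $p$ is equivalent to $\ker p=\ker p^2$ on $X$. It is also equivalent to $pX=p^2X$. The first condition passes to subobjects and the second to quotients. So property 1 finishes the proof. ∎

## 3. Gluing

Let $\mathcal A,\mathcal B$ be measured categories. A *bimodule* is a $k$-bilinear functor $M(X,Y)$ to $k$-modules, contravariant in $X\in\mathcal A$ and covariant in $Y\in\mathcal B$. We write its actions as composition. Call $M$ *torsion-free* if $ime=0$ implies $m=0$ whenever $i$ is monic and $e$ is epic. For $m\in M(X,Y)$ put
$$r(m)=\inf\big\{\ell(X/X')+\ell(Y')\ :\ X'\subseteq X,\ Y'\subseteq Y,\ m\mapsto0\in M(X',Y/Y')\big\}.$$

The *collage* $\mathcal E$ of $M$ is the additive category with objects $(X,Y)\in\mathcal A\times\mathcal B$ and morphisms
$$f=\begin{pmatrix}a&0\\m&b\end{pmatrix}:(X,Y)\to(X_1,Y_1),$$
where $a:X\to X_1$, $b:Y\to Y_1$ and $m\in M(X,Y_1)$. Composition is matrix multiplication. The *diagonal* morphisms, those with $m=0$, form the subcategory $\mathcal A\times\mathcal B$.

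**Lemma 3.1 (gluing).** *If $M$ is torsion-free, then*
$$\operatorname{rk}f=\operatorname{rk}a+\operatorname{rk}b+r(\bar m)\tag{2}$$
*is a Sylvester rank on $\mathcal E$, where $\bar m$ is the image of $m$ in $M(\ker a,\operatorname{coker}b)$. It is integral, or satisfies $(*)$, if the ranks on $\mathcal A$ and $\mathcal B$ do.*

*Proof.* All subobjects and quotients are taken in $\mathcal A\times\mathcal B$, measured by the sum of the two lengths. A *null pair* for $f:V\to W$ is a pair $V'\subseteq V$, $W'\subseteq W$ such that $V'\to V\to W\to W/W'$ is zero in $\mathcal E$. Its *cost* is $\ell(V/V')+\ell(W')$.

We first show that (2) is the infimum of the costs of null pairs. Let $((X',Y'),(X_1',Y_1'))$ be null. Then $aX'\subseteq X_1'$ and $bY'\subseteq Y_1'$, so
$$\ell\big(X/(X'\cap\ker a)\big)\le\ell(X/X')+\ell(X_1'),\qquad \ell(Y_1'+\operatorname{im}b)\le\ell(Y_1')+\ell(Y/Y').$$
Thus $((X'\cap\ker a,Y),(0,Y_1'+\operatorname{im}b))$ is a null pair of no greater cost. It therefore suffices to consider null pairs $((X'',Y),(0,Y''))$ with $X''\subseteq\ker a$ and $Y''\supseteq\operatorname{im}b$. The infimum of their costs is (2).

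*(S1).* Let $(V',W')$ be null for $f$, and let $g$ be diagonal. When the composites are defined, $(V',gW')$ is null for $gf$ and $(g^{-1}V',W')$ is null for $fg$. Neither has greater cost.

Multiplying $f$ on either side by $\left(\begin{smallmatrix}1&0\\n&1\end{smallmatrix}\right)$ replaces $m$ by $m+na$ or $m+bn$, which leaves (2) unchanged. Every morphism is a product of these two kinds:
$$\begin{pmatrix}a&0\\m&b\end{pmatrix}=\begin{pmatrix}a&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\m&1\end{pmatrix}\begin{pmatrix}1&0\\0&b\end{pmatrix}.$$
This proves (S1).

*(S3).* Since $M$ is torsion-free, monomorphisms and epimorphisms of $\mathcal A\times\mathcal B$ remain monic and epic in $\mathcal E$. Let $(V',W')$ be null for
$$\begin{pmatrix}f_1&h\\0&f_2\end{pmatrix}:V_1\oplus V_2\to W_1\oplus W_2.$$
Put $V_1'=V'\cap V_1$, and let $V_2'$ be the image of $V'$ in $V_2$. Define $W_1',W_2'$ in the same way.

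The map $V_1'\to W_1/W_1'$ induced by $f_1$ vanishes after composition with the monomorphism $W_1/W_1'\to(W_1\oplus W_2)/W'$. So it is zero. The map $V_2'\to W_2/W_2'$ induced by $f_2$ vanishes after precomposition with the epimorphism $V'\to V_2'$. So it is zero too.

Thus $(V_i',W_i')$ is null for $f_i$. The two costs add up to the cost of $(V',W')$, which proves (S3).

*(S2).* One inequality is (S3). The other holds because direct sums of null pairs are null.

The last assertion follows from (2). ∎

**Corollary 3.2.** *Let $\mathcal A$ be measured, and let $M$ be a torsion-free $\mathcal A$-bimodule containing $\mathcal A(-,-)$ as a sub-bimodule. There are a rank-preserving functor $\iota:\mathcal A\to\mathcal A'$ to a measured category and a bimodule map*
$$\theta:M(X,Y)\to\mathcal A'(\iota X,\iota Y)$$
*that extends $\iota$ and satisfies $\operatorname{rk}\theta(m)=r(m)$. Integrality and $(*)$ pass from $\mathcal A$ to $\mathcal A'$.*

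*Proof.* Let $H:\mathcal E\to\mathcal A'$ be the envelope of the collage. The elements $1_X\in M(X,X)$ give a natural transformation $e_X:H(X,0)\to H(0,X)$. The element $1_X$ vanishes in $M(X',X/Y')$ exactly when $X'\subseteq Y'$. So $r(1_X)=\ell(X)$, and $e_X$ is invertible. Put $\iota X=H(X,0)$ and $\theta(m)=e_Y^{-1}H(m)$. ∎

## 4. Existence

**Theorem 4.1.** *Let $\mathcal E$ be an additive category with a Sylvester rank satisfying $(*)$, and let $\Sigma$ be a rank-preserving autoequivalence. There is a rank-preserving functor $G:\mathcal E\to\mathcal S$ to a split measured category with $G\Sigma\cong G$.*

*If $k$ is a field, one can take $\mathcal S=\operatorname{proj}U$ for a rank ring $U$. If the rank is also integral, one can take $U$ to be a skew field.*

*Proof.* By Lemma 2.1 we may assume that $\mathcal E=\mathcal A$ is measured.

*Step 1: trivialising $\Sigma$.* Apply Corollary 3.2 to the torsion-free bimodule
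$$M(X,Y)=\mathcal A(X,Y)\oplus\mathcal A(X,\Sigma Y).$$
The elements $u_X=(0,1_{\Sigma X})\in M(\Sigma X,X)$ are natural in $X$. The element $u_X$ vanishes in $M(X',X/Y')$ exactly when $X'\subseteq\Sigma Y'$. Since $\Sigma$ preserves lengths, $r(u_X)=\ell(X)$. So $\theta(u)$ is an isomorphism $\iota\Sigma\cong\iota$.

It now suffices to map $\mathcal A'$ to a category $\mathcal S$ of the required kind, so we may forget $\Sigma$.

*Step 2: $k$ is a field.* Replacing $\mathcal A$ by $\mathcal A\times\operatorname{proj}k$, we may assume that there is an object $O$ of length $1$. We take all categories to be small. Consider
$$M(X,Y)=\mathcal A(X,Y)\oplus\bigoplus_{P,Q\in\mathcal A}\mathcal A(Q,Y)\otimes_k\mathcal A(X,P).$$
This bimodule is torsion-free because $k$ is a field. Let $\iota$ and $\theta$ be as in Corollary 3.2.

Let $j:P'\to P$ be monic, and consider $1_Q\otimes j\in M(P',Q)$. A tensor product of non-zero vectors is non-zero. So this element vanishes in $M(X',Q/Y')$ exactly when $X'=0$ or $Y'=Q$. Therefore
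$$\operatorname{rk}\big(\theta(1_Q\otimes1_P)\circ\iota j\big)=r(1_Q\otimes j)=\min(\ell(P'),\ell(Q)).$$
This has two consequences.

* For $Q=P'$ the composite is invertible. Hence $\iota j$ is a split monomorphism.
* For $j=1_P$ and $Q=O^n$ with $n\ge\ell(P)$, we get a monomorphism $\iota P\to(\iota O)^n$.

Repeat the construction with $\iota O$ in place of $O$, and continue. Let $\mathcal S$ be the colimit of the resulting sequence $\mathcal A\to\mathcal A'\to\mathcal A''\to\cdots$. The functors are exact and preserve lengths, so $\mathcal S$ is measured.

Each object and each monomorphism of $\mathcal S$ comes from a finite stage. Hence $\mathcal S$ is split, and every object is a summand of a power of $O$. It follows that $U=\operatorname{End}_{\mathcal S}(O)$ is regular and that $\mathcal S(O,-):\mathcal S\to\operatorname{proj}U$ is an equivalence.

In the integral case all lengths in $\mathcal S$ are integers. Then $O$ is simple and $U$ is a skew field.

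*Step 3: $k=\mathbb Z$.* By $(*)$, each object decomposes naturally as $X=\ker(p\cdot1_X)\oplus pX$. So $\ell_p(X)=\ell(\ker(p\cdot 1_X))$ is additive. The kernels for distinct primes are independent subobjects of $X$. Hence $\ell_0=\ell-\sum_p\ell_p$ is non-negative and additive.

The measured category $\mathcal A/\ker\ell_p$ is $\mathbb F_p$-linear, since $\ell_p(pX)=0$. The measured category $\mathcal A/\ker\ell_0$ is $\mathbb Q$-linear, since $\ell_0$ vanishes on the kernel and cokernel of every $p\cdot1_X$.

By Step 2 there are rank-preserving functors $\mathcal A/\ker\ell_p\to\operatorname{proj}U_p$, for $p$ prime or zero. Let $\mathcal S\subseteq\prod_p\operatorname{proj}U_p$ consist of the families of finite total dimension. It is split and measured. The functor $\mathcal A\to\mathcal S$ preserves ranks because $\ell=\ell_0+\sum_p\ell_p$. ∎

Condition $(*)$ is also necessary. In a split category every morphism $f$ admits $g$ with $fgf=f$. For $f=p\cdot 1_X$ this gives $p\cdot 1_X=p^2g$, and $(*)$ follows from (S1).

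Over a field $(*)$ is automatic, since each prime is zero or invertible.

## 5. Amalgamation and uniqueness

**Lemma 5.1.** *Let $F_i:\mathcal C\to\mathcal A_i$ ($i=1,2$) be functors to measured categories with $\operatorname{rk}F_1c=\operatorname{rk}F_2c$ for every morphism $c$. Assume one of the following:*

(i) *$\mathcal C$ is abelian and the $F_i$ are exact;*

(ii) *$\mathcal C$ is triangulated, the $F_i$ are homological, and the $\mathcal A_i$ are split.*

*Then the bimodule*
$$M(X,Y)=\mathcal A_2(F_2-,Y)\otimes_{\mathcal C}\mathcal A_1(X,F_1-)$$
*is torsion-free. The elements $m_Z=1\otimes1\in M(F_1Z,F_2Z)$ are natural in $Z$, and*
$$r(m_Z)=\ell(F_1Z)=\ell(F_2Z).$$

*Proof.* Suppose $x:X\to F_1Z$ and $c:Z\to Z''$ satisfy $F_1c\circ x=0$. Then $x$ factors through $F_1c'$ for some $c'$ with $cc'=0$. In case (i), take the kernel of $c$. In case (ii), take the preceding map in a triangle and use that $X$ is projective.

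Hence the $\mathcal C$-module $\mathcal A_1(X,F_1-)$ is a filtered colimit of representable functors, indexed by its elements. In particular it is flat. Dually, $\mathcal A_2(F_2-,Y)$ is flat. Epimorphisms in $X$ and monomorphisms in $Y$ induce injections of these modules, so $M$ is torsion-free.

Naturality of $m_Z$ is the defining relation of the tensor product.

Let $j:X'\to F_1Z$ be a subobject and $q:F_2Z\to F_2Z/Y'$ a quotient, with $qm_Zj=q\otimes j=0$. The group $M(X',F_2Z/Y')$ is the filtered colimit of the groups $\mathcal A_2(F_2Z',F_2Z/Y')$ over pairs $(Z',\,x:X'\to F_1Z')$. So there are $c:Z'\to Z$ and $x$ with
$$j=F_1c\circ x,\qquad q\circ F_2c=0.$$
It follows that
$$\ell(X')\le\operatorname{rk}F_1c=\operatorname{rk}F_2c\le\ell(Y').$$
Thus $r(m_Z)\ge\ell(F_1Z)$. Taking $X'=Y'=0$ gives equality. ∎

**Proof of Theorem 1.** We have seen that every $\rho_F$ satisfies $(*)$. Conversely, let $\rho$ satisfy $(*)$. Theorem 4.1 gives a rank-preserving, hence homological, functor $F:\mathcal C\to\mathcal S$ with $F\Sigma\cong F$. This is a triangle functor to the split target $(\mathcal S,\mathrm{id})$, and it induces $\rho$. The assertions over a field are part of Theorem 4.1.

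Equivalent functors clearly induce the same rank function. Conversely, let $F_i:\mathcal C\to\mathcal S_i$ induce the same rank function, and let $\sigma_i:F_i\Sigma\to\Sigma F_i$ be their structure isomorphisms. Let $\mathcal E$ be the collage of the bimodule in Lemma 5.1(ii). By Lemma 3.1 it has a Sylvester rank satisfying $(*)$.

For $x:X\to F_1Z$ and $y:F_2Z\to Y$ put
$$\Sigma(y\otimes x)=(\Sigma y\circ\sigma_{2,Z})\otimes(\sigma_{1,Z}^{-1}\circ\Sigma x).$$
This defines natural bijections $M(X,Y)\to M(\Sigma X,\Sigma Y)$. Together with the suspensions of $\mathcal S_1$ and $\mathcal S_2$, they give an autoequivalence $\Sigma$ of $\mathcal E$. It preserves the rank (2), and
$$\Sigma(m_Z)\circ\sigma_{1,Z}=\sigma_{2,Z}\circ m_{\Sigma Z}.\tag{3}$$

Theorem 4.1 gives a rank-preserving $G:\mathcal E\to\mathcal S$ and an isomorphism $\gamma:G\Sigma\cong G$. The restrictions $G_i:\mathcal S_i\to\mathcal S$ are exact, so with $\gamma$ they are triangle functors to $(\mathcal S,\mathrm{id})$.

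By Lemma 5.1, the maps $G(m_Z)$ form a natural isomorphism $G_1F_1\cong G_2F_2$. By (3) and the naturality of $\gamma$, it is an isomorphism of triangle functors. ∎

Over a field, this proof lets us take the common extension $\mathcal S$ to be $\operatorname{proj}U$. If $\mathcal S_1$ and $\mathcal S_2$ have integral lengths, $U$ can be a skew field.

**Proof of Corollary 2.** The conditions are necessary because a graded skew field has characteristic zero or a prime.

Conversely, assume them. In the envelope of $\mathcal C$, either one prime is zero on all objects $HX$, or all primes are invertible on them. Both properties pass to subquotients. For the second, use that a monic or epic endomorphism in a measured category is invertible.

The envelope is therefore linear over a prime field. Apply the integral case of Theorem 4.1 over that field. ∎

**Proof of Theorem 5.** (a) Necessity follows as in §4, since $p=p^2y$ for some $y$ in any regular ring. For sufficiency, apply Theorem 4.1 to finitely generated free $R$-modules, with $\Sigma=\mathrm{id}$. The ring $\operatorname{End}_{\mathcal S}(GR)$ is regular and inherits a Sylvester matrix rank function from $\mathcal S$. This pulls back to the given one on $R$.

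(b) For $i=1,2$, let $H_i$ be the envelope functor from finitely generated free $R_i$-modules to $\mathcal A_i$. Let $\mathcal C$ be the category $\mathcal F^{op}$ from the proof of Lemma 2.1, formed for $R_0$. It is Freyd's free abelian category on $R_0$ [Fr]: every additive functor from finitely generated free $R_0$-modules to an abelian category extends to an exact functor on $\mathcal C$.

We obtain exact functors $F_i:\mathcal C\to\mathcal A_i$. The two additive functions $\ell\circ F_i$ agree on cokernels of matrices over $R_0$. These generate $K_0(\mathcal C)$, so the functions agree everywhere.

By Lemma 5.1(i), the objects $H_1R_1$ and $H_2R_2$ become isomorphic in the envelope of the collage, compatibly with the action of $R_0$. Hence $R_1*_{R_0}R_2$ acts on this object of length $1$. The ranks of matrices under this action give the required extension. ∎

## 6. Lifting to dg enhancements

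In this section $k$ is a field. For a rank ring $U$, let $\mathscr P(U)$ be the dg category with the objects of $\operatorname{proj}U$, zero differential, and morphisms $\operatorname{Hom}_U(P,Q)[t^{\pm1}]$.

Since $U$ is regular, a perfect dg $U[t^{\pm1}]$-module has finitely generated projective cohomology and is quasi-isomorphic to it. Thus $\mathscr P(U)$ is quasi-equivalent to $\operatorname{per}_{dg}U[t^{\pm1}]$, and $H^0\mathscr P(U)$ is the split target $\operatorname{proj}U$.

An *extension* will mean a rank-preserving functor $\iota:\operatorname{proj}U\to\operatorname{proj}U'$, where $U'$ is a rank ring, and a skew field if $U$ is one. It induces a dg functor $\mathscr P(U)\to\mathscr P(U')$. Every infinite sequence of extensions maps compatibly into a single extension: take the colimit and apply Theorem 4.1.

Let $\mathscr C$ be pretriangulated, and put $\mathcal G=H^*\mathscr C$ and $\mathcal C=H^0\mathscr C$. The graded category $\mathcal G$ is obtained from $\mathcal C$ by adjoining natural isomorphisms $X\to\Sigma X$ of degree $-1$. Consequently, triangle functors $\mathcal C\to\operatorname{proj}U$ are the same as graded functors $\mathcal G\to\mathscr P(U)$ that are homological on $\mathcal C$. Their isomorphisms correspond as well.

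For two such functors, let $HH^{n,j}(F,F')$ be the Hochschild cohomology of $\mathcal G$ with coefficients in $\mathscr P(U)(F-,F'-)$. Here $n$ is the number of arguments of a cochain and $j$ is its internal degree.

**Lemma 6.1.** *Every rank ring $U$ has an extension $\iota$ such that*
$$HH^{n,j}(F,F')\to HH^{n,j}(\iota F,\iota F')$$
*is zero for all such $F,F'$, all $n\ge2$ and all $j$.*

*Proof.* For $P,Q\in\operatorname{proj}U$ put $Q^\vee=\operatorname{Hom}_U(Q,U)$ and
$$M(P,Q)=\operatorname{Hom}_k(Q^\vee\otimes_kP,\,U).$$
The map $f\mapsto(\lambda\otimes x\mapsto\lambda(fx))$ embeds $\operatorname{Hom}_U(P,Q)$ as a sub-bimodule. The bimodule $M$ is torsion-free because $\operatorname{proj}U$ is split.

Corollary 3.2 followed by Theorem 4.1 gives an extension $\iota$ whose action on morphisms factors through $M$ by bimodule maps. It therefore suffices to show that Hochschild cohomology with coefficients in $M(F-,F'-)[t^{\pm1}]$ vanishes for $n\ge2$.

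Fix $j$. Setting $t=1$ identifies cochains of internal degree $j$ with arbitrary multilinear maps into $M(F-,F'-)$. It also turns $F$ and $F'$ into functors $\bar F,\bar F'$ from the ungraded category underlying $\mathcal G$ to $\operatorname{proj}U$. We absorb the Koszul sign in the differential by replacing $\bar F'(a)$ with $(-1)^{j|a|}\bar F'(a)$, which is again a functor.

The Hochschild complex becomes $\operatorname{Hom}_k(B_\bullet,U)$, where $B_\bullet$ is the bar complex
$$B_n=\bigoplus_{X_0,\dots,X_n}(\bar F'X_n)^\vee\otimes\mathcal G(X_{n-1},X_n)\otimes\cdots\otimes\mathcal G(X_0,X_1)\otimes\bar FX_0 .$$
Its cohomology is $\operatorname{Hom}_k(\operatorname{Tor}_n^{\mathcal G}((\bar F')^\vee,\bar F),U)$. It remains to show that $\bar F$ has flat dimension at most $1$ as an ungraded $\mathcal G$-module.

The restriction $F|_{\mathcal C}$, viewed as a functor to vector spaces, is homological. So it is a flat $\mathcal C$-module, as in Lemma 5.1. Let $\bar F[t^{\pm1}]$ be the $\mathcal G$-module on which a homogeneous $a$ acts as $\bar F(a)t^{|a|}$. Since $\mathcal G^i(-,Y)\cong\mathcal C(-,\Sigma^iY)$, the natural map
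$$\mathcal G\otimes_{\mathcal C}F|_{\mathcal C}\to\bar F[t^{\pm1}]$$
is an isomorphism. Hence $\bar F[t^{\pm1}]$ is flat, and
$$0\to\bar F[t^{\pm1}]\xrightarrow{\,t-1\,}\bar F[t^{\pm1}]\to\bar F\to0$$
is a flat resolution. ∎

We now apply the usual $A_\infty$ obstruction theory, using Lemma 6.1 to remove each obstruction. We need three standard facts over a field; see [LH], [Se, Chapter I] and [COS].

* $\mathscr C$ is $A_\infty$-equivalent to an $A_\infty$-structure $(m_2,m_3,\dots)$ on $\mathcal G$ with $m_1=0$, by an equivalence inducing the identity on cohomology.
* Isomorphism classes of quasi-functors correspond to isomorphism classes of cohomologically unital $A_\infty$-functors.
* An $A_\infty$-natural transformation is an isomorphism if its components are invertible in cohomology.

**Proposition 6.2.** (i) *For every triangle functor $F:\mathcal C\to\operatorname{proj}U$ there are an extension $\iota$ and a quasi-functor $\Phi:\mathscr C\to\mathscr P(U')$ with $H^0\Phi\cong\iota F$ as triangle functors.*

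(ii) *If quasi-functors $\Phi,\Phi':\mathscr C\to\mathscr P(U)$ induce isomorphic triangle functors, then $\iota\Phi\cong\iota\Phi'$ for some extension $\iota$.*

*Proof.* We use cochains on the bar construction of $(\mathcal G,m_2,m_3,\dots)$ with values in $\mathscr P(U)$. A subscript denotes the component with that number of arguments, called its *arity*. The convolution product adds arities. The differential is $\partial=\partial_1+\partial_2+\cdots$, where $\partial_i$ comes from $m_{i+1}$ and raises arity by $i$.

An $A_\infty$-functor is a map on objects together with a degree $1$ cochain $\tau=\tau_1+\tau_2+\cdots$ satisfying $\partial\tau+\tau^2=0$. If $\tau_1$ and $\tau_1'$ encode graded functors, the corresponding Hochschild differential is
$$\delta\phi=\partial_1\phi+\tau_1'\phi-(-1)^{|\phi|}\phi\tau_1.$$

(i) Let $\tau_1$ encode $F$. Suppose $n\geq2$ and that we have $\tau=\tau_1+\dots+\tau_{n-1}$ such that $R=\partial\tau+\tau^2$ vanishes in arities at most $n$. For $n=2$ this is the functoriality of $F$.

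The identity $\partial R+\tau R-R\tau=0$, in arity $n+2$, gives $\delta R_{n+1}=0$. By Lemma 6.1, after an extension there is $\tau_n$ with $\delta\tau_n=-R_{n+1}$. Adding $\tau_n$ to $\tau$ changes $R$ by $\delta\tau_n$ plus terms of arity at least $n+2$. This completes the inductive step.

Pass to a common extension of all the stages. Then $\sum_n\tau_n$ is an $A_\infty$-functor inducing $\iota F$ on cohomology. In particular it is cohomologically unital.

(ii) Represent $\Phi,\Phi'$ by $\tau,\tau'$. Put
$$D\eta=\partial\eta+\tau'\eta-(-1)^{|\eta|}\eta\tau,$$
so that $D^2=0$. An $A_\infty$-natural transformation is a degree $0$ cochain $\eta=\eta_0+\eta_1+\cdots$ with $D\eta=0$.

Let $\eta_0$ be the given isomorphism of graded functors. Then $D\eta_0$ vanishes in arities at most $1$. Suppose $n\ge1$ and that $\eta=\eta_0+\dots+\eta_{n-1}$ has $D\eta$ vanishing in arities at most $n$.

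From $D^2=0$ we get $\delta\big((D\eta)_{n+1}\big)=0$. Since $n+1\ge2$, Lemma 6.1 gives, after an extension, a cochain $\eta_n$ with $\delta\eta_n=-(D\eta)_{n+1}$. Then $D(\eta+\eta_n)$ vanishes in arities at most $n+1$.

In a common extension of all the stages we obtain a natural transformation with invertible components. ∎

**Proof of Theorem 3.** Part (a) follows from Theorem 1 and Proposition 6.2(i).

In (b), sufficiency is clear. Suppose the two rank functions agree. By the proof of Theorem 1, there are rank-preserving triangle functors $G_i:H^0\mathscr D_i\to\operatorname{proj}U$ with $G_1H^0\Phi_1\cong G_2H^0\Phi_2$.

Apply Proposition 6.2(i) first to $G_1$ and then to the extended $G_2$. This lifts both to rank-preserving quasi-functors $\Psi_i$ with a common target. Now apply Proposition 6.2(ii) to $\Psi_1\Phi_1$ and $\Psi_2\Phi_2$. ∎

**Proof of Corollary 4.** Let $\Phi:\operatorname{per}_{dg}A\to\mathscr P(U)$ induce $\rho$. Put $P=\Phi(A)$ and $V=\operatorname{End}_U(P)$. Then $V$ is regular, and $Q\mapsto\dim(Q\otimes_VP)$ makes $\operatorname{proj}V$ measured.

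Represent $\Phi$ by a dg functor on a cofibrant replacement of $\operatorname{per}_{dg}A$ with the same objects. Taking endomorphisms of the object $A$ gives dg algebra maps
$$A\leftarrow A'\to V[t^{\pm1}],$$
where the first is a surjective quasi-isomorphism. It has a section because $A$ is cofibrant. We obtain a homomorphism $A\to V[t^{\pm1}]$.

A quasi-functor between dg categories of perfect modules is determined up to isomorphism by its restriction to the source algebra [To, §7]. Hence $\Phi$ is isomorphic to
$$X\mapsto\big(X\otimes_A^LV[t^{\pm1}]\big)\otimes_{V[t^{\pm1}]}P[t^{\pm1}].$$
This gives the formula for $\rho$. In the integral case $U=D$ is a skew field and $P\cong D^n$ with $n=\rho(1_A)$, so $V\cong M_n(D)$. ∎
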